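\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}\newcommand{\gt}{\mathfrak t}
\newcommand{\gz}{\mathfrak z^*}\newcommand{\gc}{\mathfrak c}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\lr}[2]{\langle#1,#2\rangle}
\newcommand{\git}{/\!\!/}\newcommand{\vir}{\mathrm{vir}}
\newcommand{\const}{\mathrm{const}}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Sym}{Sym}
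\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}

\title{Residue mirror symmetry for linear quotients in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

The Toric Residue Mirror Conjecture of Batyrev and Materov \cite{BM},
which goes back to Morrison and Plesser \cite{MP}, identifies a
generating series of intersection numbers on spaces of rational curves
with a finite sum over the critical points of a mirror function. It was
proved by Szenes and Vergne \cite{SV} and by Borisov \cite{Bo}, and
extended to complete intersections in \cite{Ka,SV2}. In these theorems
the target is a quotient by a torus, the curve is $\mathbb P^1$, and the
anticanonical class is nef. The aim of this paper is to remove all three
restrictions.

We first describe the setting. Let $V$ be a representation of a connected
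reductive group $G$, with weights $\alpha_1,\dots,\alpha_n$, and let
$\theta$ be a stability parameter. We assume only that $\C[V]^G=\C$ and
that semistable points are stable, so that $X=V\git_\theta G$ is a
projective orbifold. Let $C$ be a smooth projective curve of genus $g$.

On the $A$-side, the Morrison--Plesser spaces are replaced by the spaces
$Q_d$ of quasimaps of degree $d$ from $C$ to $X$. A Weyl-invariant
polynomial $P$ on the Cartan subalgebra $\gt$ defines a cohomology class
on each $Q_d$. On the $B$-side we consider the equations
\[ (-1)^{\lr{2\rho}\lambda}\prod_{i=1}^n
\alpha_i(u)^{\lr{\alpha_i}\lambda}=q^\lambda,
\qquad\lambda\text{ a cocharacter},\]
for $u\in\gt$. They describe the critical points of a multivalued
function $S$. Our main result, Theorem \ref{main}, reads in the simplest
case
\begin{equation}\label{intro}
\sum_d q^d\int_{[Q_d]^\vir}P=\sum_{u\bmod W}P(u)H(u)^{g-1},\qquad
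H=\frac{\prod_i\alpha_i\cdot\det\partial^2S}{\prod_{a\text{ root}}a},
\end{equation}
for $q$ near the large volume limit. Two points are essential. First,
only the critical points which tend to $0$ in this limit are counted.
Without positivity there may be others, and the series need not be
rational (Example \ref{hirz}). Second, the critical points must be taken
on the manifold $\gt/W$, and in general each contributes a Grothendieck
residue. The customary rule of discarding all solutions on the walls of
the Weyl chambers (cf.\ \cite{HT}) gives a wrong answer already for a
smooth Fano sixfold (Example \ref{kron}). The theorem also allows a
twist, which covers all multiplicative characteristic classes of index
bundles.

Formulas of the shape \eqref{intro} were predicted in physics
\cite{NS,BZ}, and are named after Vafa and Intriligator. They are known
in all genera for Grassmannians \cite{ST,MO}, and, by recent work of
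Ontani, Sinha and Xu \cite{OSX}, for partial flag varieties. Nonabelian
residue mirror symmetry was proposed in \cite{KOUY}. The closest general
result is due to Ontani \cite{On}. He treats genus zero, assuming that
$G$ acts freely on the stable locus and that the quotient by a maximal
torus is proper and semi-positive, and he expresses the series as the
restriction of a rational function on a larger torus. The need to select
critical points when a toric variety is not nef is familiar from quantum
cohomology \cite{GW,CCIT}. In another direction, Halpern-Leistner and
Fernandez Herrero \cite{HLH} compute $K$-theoretic gauged invariants of
$V$ in all genera by a recursion starting from the index formula of
Teleman and Woodward \cite{TW}. Their work is a basic input here.

We now outline the proof. After the preliminaries of \S\ref{sec:prelim},
we define the $B$-side and state the theorem in \S\ref{sec:vacua}. The
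argument is an induction on the rank, in which the case $X=\emptyset$ has
real content: in genus one it says that there are no critical points near
$0$. In \S\ref{sec:origin} we apply this to centralizers to separate the
small critical points from the rest. In \S\ref{sec:index} we show that,
after a large twist by the polarization, an index on $Q_d$ equals an index
on the stack of $G$-bundles. A statement of this kind is proved in
\cite{HLH} with the level growing together with the twist; we need the
level to stay fixed. By \cite{TW}, the index is then a sum over all
solutions of a multiplicative analogue of our equations. In
\S\ref{sec:tropical} we locate these solutions by taking logarithms, as
Szenes and Vergne did in the toric case. In \S\ref{sec:proof} we insert
high powers of a function which equals $1$ at the identity and is small at
all distant solutions. This isolates \eqref{intro}.

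No condition is imposed on the quotient by the maximal torus, on the
stabilizers beyond their finiteness, or on the nondegeneracy of the
critical points. We do not treat noncompact quotients or insertions of odd
degree.

\section{Preliminaries: linear quotients and quasimaps}\label{sec:prelim}

\subsection{Stability}
Let $G$ be a connected complex reductive group of rank $r$, with maximal
torus $T$, cocharacter lattice $\Gamma\subset\gt=\operatorname{Lie}T$,
Weyl group $W$ and roots $\Delta$. The sum $2\rho$ of the positive roots
is even on coroots, and $\pi_1(G)$ is the quotient of $\Gamma$ by the
coroot lattice. Let $\gz$ be the real span of the characters of $G$, and
put $\cK=\Hom(\pi_1(G),\C^*)$. For $q\in\cK$ we write $q^\lambda$ for its
value on $\lambda\in\Gamma$; thus $\log|q|\in\gz$.

Let $V$ be a representation with weights $\alpha_1,\dots,\alpha_n$, let
$\kappa=\sum\alpha_i$, and let $\theta\in\gz$. A point $v\in V$ is
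\emph{semistable} (\emph{stable}) if $\lr\theta\eta\ge0$ ($>0$) for each
nontrivial one-parameter subgroup $\eta$ such that
$\lim_{t\to0}\eta(t)v$ exists.

\begin{definition}
The triple $(G,V,\theta)$ is \emph{admissible} if $\C[V]^G=\C$ and every
semistable point is stable. The semistable locus may be empty. We call $V$
\emph{acute} if its weights lie in an open half-space. Averaging over $W$,
this means that $\lr{\alpha_i}\zeta>0$ for all $i$ and some central
cocharacter $\zeta$.
\end{definition}

The numerical criterion involves only the finitely many cones spanned by
weights. Hence a small change of $\theta$ preserves admissibility and the
stable locus. Also, for stable $v$ and $\eta$ as above,
$\lr\theta\eta\ge c|\eta|$ with a uniform $c>0$.

\begin{lemma}\label{luna}
Let $(G,V,\theta)$ be admissible, and let $\C^*$ act on $V$ by scaling.
Let $D\subset T\times\C^*$ be a closed subgroup, and let $L$ be the
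identity component of its centralizer in $G$. Then $\C[V^D]^L=\C$. If $D$
is infinite and contained in $T$, then $V^D$ has no $L$-semistable points.
\end{lemma}
\begin{proof}
By Luna's criterion \cite{Lu}, a point fixed by $D$ and semistable for the
connected centralizer of $D$ is semistable for the whole group. This
extends from rational to real parameters, because the parameters for which
a point is semistable form a closed rational cone. Stable points have
finite stabilizers, which gives the second claim. For the first, apply the
criterion to $G\times\C^*$ and the character $(0,1)$. Its semistable
points are those where an invariant of positive degree is nonzero.
\end{proof}

\subsection{Quasimaps}
Fix a smooth connected projective curve $C$ of genus $g$ and a point
$o\in C$. A \emph{quasimap} of degree $d\in\pi_1(G)$ is a pair $(E,s)$,
where $E$ is a $G$-bundle of degree $d$ on $C$ and $s$ is a generically
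stable section of $E(V)$. For an admissible triple, quasimaps form a
proper Deligne--Mumford stack $Q_d$ with projective coarse space and a
perfect obstruction theory \cite{CKM,Sch,HLH}. If $\cE$ is the universal
bundle and $\pi$ is the projection along $C$, the virtual tangent class is
$R\pi_*\cE(V)-R\pi_*\cE(\mathfrak g)$, of rank
\[ N_d=\lr\kappa d+(1-g)(n-\dim G).\]
A $W$-invariant power series $P$ on $\gt$ defines characteristic classes
$P(\cE)$ and $P(\cE_o)$, where a character is sent to the first Chern
class of its associated line bundle. For a second such series $\phi$,
vanishing to second order at $0$, set
\[ A_d(P,\phi)=\int_{[Q_d]^\vir}P(\cE_o)\,
\exp\bigl(-\pi_*\phi(\cE)\bigr).\]

\section{Vacua and their residues}\label{sec:vacua}

Let $\B\subset\gt$ be a closed ball about $0$ for a $W$-invariant
Hermitian norm. A \emph{twist} is a $W$-invariant function $\phi$,
holomorphic near $\B$ and vanishing to second order at $0$. A family of
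twists is \emph{bounded} if it is uniformly bounded on a common
neighborhood of $\B$. Let $U=\{\prod\alpha_i\ne0\}\subset\gt$. For
$q\in\cK$ consider the equations
\begin{equation}\label{bethe}
p_\lambda(u):=(-1)^{\lr{2\rho}\lambda}e^{\partial_\lambda\phi(u)}
\prod_{i=1}^n\alpha_i(u)^{\lr{\alpha_i}\lambda}=q^\lambda,
\qquad\lambda\in\Gamma,
\end{equation}
on $U\cap\B$. Near a solution $u_0$ there is a function $S$ with
$\partial_\lambda S=\log(p_\lambda/q^\lambda)$, where we take the branch
vanishing at $u_0$. As $p_{w\lambda}(wu)=p_\lambda(u)$, the function $S$
is invariant under the stabilizer of $u_0$ in $W$. It therefore descends
to a germ on $\gt/W$, which is smooth by Chevalley's theorem.

\begin{definition}
A \emph{vacuum} is a solution whose image in $\gt/W$ is a critical point
of this germ. We identify vacua in the same $W$-orbit.
\end{definition}

Every regular solution is a vacuum. A solution on a wall may or may not be
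one.

Let $du$ be the volume form on $\gt$ normalized by $\Gamma$. The Jacobian
of $\gt\to\gt/W$ is a constant multiple of $\prod_{a>0}a$, so
\[ \nu=\frac{\prod_{a\in\Delta}a}{\prod_i\alpha_i}\,(du)^{\otimes2}\]
is a nowhere vanishing section of the square of the canonical bundle of
$U/W$. In local coordinates $y_1,\dots,y_r$ at an isolated vacuum $y$,
write $\nu=(dy)^{\otimes2}/e$ and $h=\det(\partial_j\partial_kS)$. The
\emph{local term} of an invariant holomorphic function $P$ is the
Grothendieck residue
\begin{equation}\label{local}
I_y(P)=\Res_y\frac{P\,e^{g-1}h^g\,dy}{\partial_1S\cdots\partial_rS}.
\end{equation}
A change of coordinates with Jacobian $J$ divides $e$ by $J^2$ and
multiplies $h$ by $J^2$ modulo the $\partial_jS$. By the transformation
law for residues \cite[Ch.~5]{GH}, \eqref{local} is unchanged. At a
nondegenerate vacuum $I_y(P)=P\,(eh)^{g-1}$, and off the walls $eh$ is the
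function $H$ of \eqref{intro}. For $g=1$, the number $I_y(1)$ is the
Milnor number of $S$, and so it is positive.

\begin{lemma}\label{cont}
Let the data depend holomorphically on a parameter. Suppose that, locally
in the parameter, the vacua in an open set $\Omega\subset U/W$ stay in a
compact subset of $\Omega$. Then they are finite in number, and the sum of
their local terms is holomorphic in the parameter. Locally, this sum is
the integral of $P$ against holomorphic forms over fixed cycles, which may
be taken arbitrarily close to the vacua.
\end{lemma}
\begin{proof}
The vacua form a compact analytic subset of an affine variety, hence a
finite set. For nearby parameters all vacua lie near this set, and they
are exactly the critical points of the deformed germs $S$. Now apply the
continuity principle for residues \cite[Ch.~5]{GH}.
\end{proof}

A \emph{large volume domain} is a set
$\cD=\{q\in\cK;\ -\log|q|\in R\theta+\gc\}$, where $R>0$ and
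$\gc\subset\gz$ is an open convex cone containing $\theta$. A sequence
$q_j$ \emph{tends to the $\theta$-limit} if $-\log|q_j|/R_j\to\theta$ for
some $R_j\to\infty$.

\begin{theorem}\label{main}
Let $(G,V,\theta)$ be admissible and let $\phi$ be a twist. There is a
large volume domain $\cD$ such that, for $q\in\cD$, the set $Y(q)$ of
vacua in $\B$ is finite and
\begin{equation}\label{eq:main}
\sum_{d\in\pi_1(G)}A_d(P,\phi)\,q^d=\sum_{y\in Y(q)}I_y(P)
\end{equation}
for every curve $C$ and every $W$-invariant function $P$ holomorphic near
$\B$. The series converges absolutely, and $\cD$ may be chosen uniformly
over a bounded family of twists. The points of $Y(q)$ tend to $0$ as $q$
tends to the $\theta$-limit.
\end{theorem}

The proof is completed in \S\ref{sec:proof}.

\begin{remark}\label{absorb}
Let $a_i$ be holomorphic germs with $a_i(0)=1$. Multiplying $p_\lambda$ by
$\prod_i a_i(\alpha_i(u))^{\lr{\alpha_i}\lambda}$ amounts to adding
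$\sum_i\int_0^{\alpha_i(u)}\log a_i$ to the twist. Adding an invariant
linear function to $\phi$ amounts to rescaling $q$. We use both facts
below without further comment.
\end{remark}

\section{The vacua near the origin}\label{sec:origin}

We shall first prove the theorem for groups with simply connected derived
group: for acute $V$ by increasing rank, and then for the other $V$. Rank
zero is trivial. So let $(G,V,\theta)$ be any admissible triple of rank
$r\ge1$; note that $\theta\neq0$. We work under the following hypothesis.

\smallskip\noindent
{\bf (I)} \emph{Theorem \ref{main} holds for acute admissible triples with
simply connected derived group and rank less than $r$. If $V$ is not
acute, it holds for such triples of every rank.}
\smallskip

Taking $g=1$ and $P=1$ in the theorem gives the following consequence.

\smallskip\noindent
{\bf (E)} \emph{An acute triple $(L,V',\theta')$ of a rank covered by
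{\rm(I)}, without semistable points, has no sequence of vacua $u_j\to0$
with bounded twists and parameters tending to the $\theta'$-limit.}
\smallskip

No condition on the derived group is needed in (E), since a vacuum for $L$
is also a vacuum for a finite cover of $L$.

\subsection{Separation of the vacua}

\begin{lemma}\label{empty}
Let $L$ be connected reductive of rank $r$, and let $\C[V']^L=\C$. Assume
that $V'$ is acute if $V$ is. Let $u_j\to0$ be vacua of $(L,V')$ for
bounded twists $\phi_j$ and parameters $q_j$.
\begin{enumerate}
\item If $V'\ne0$, then $\log|q_j|$ is unbounded. This remains true when
each $\alpha_i(u)$ in \eqref{bethe} is replaced by $\alpha_i(u)+w_j$, with
$w_j\to0$.
\item Suppose that $V'$ has no $\theta$-semistable points, and that a
nonzero central cocharacter $\lambda$ of $L$ acts trivially on $V'$. Then
$q_j$ does not tend to the $\theta$-limit.
\end{enumerate}
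\end{lemma}
\begin{proof}
Assume first that $V$ is acute. Then (1) follows from
$p_\zeta(u_j)\to0$. Suppose that (2) fails. Since
$\log|p_\lambda(u_j)|$ is bounded, we have $\lr\theta\lambda=0$. Choose a
connected subgroup $L'$ of rank $r-1$, containing the derived group, with
$L=L'\cdot\lambda(\C^*)$, and write $u_j=u_j'+s_j\lambda$. Then $u'_j$ is a
vacuum of $(L',V')$ for the restriction of $q_j$ and the twist
$\phi_j(\cdot+s_j\lambda)$. As $V'$ has no $L'$-semistable points, this
contradicts (E).

Now let $V$ be non-acute, and put $w_j=0$ in case (2). With $\C^*$ acting
by scaling, $V'$ is an acute representation of $L\times\C^*$. The point
$(u_j,w_j)$ is a vacuum for it, with parameter
$\bigl(q_j,\prod_i(\alpha_i(u_j)+w_j)\bigr)$, the product being over the
weights of $V'$. If either assertion fails, a subsequence of these
parameters tends to the $(a\theta,b)$-limit, with $a,b\ge0$ not both zero,
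and $a=0$ in case (1). If $a>0$, there are no semistable points because
there are none for $L$. If $a=0$, there are none because $\C[V']^L=\C$.
Again this contradicts (E).
\end{proof}

\begin{prop}\label{gap}
Let $\B'\subset\B$ be a smaller ball, and fix a bounded family of twists.
There is a large volume domain $\cD$ such that, for $q\in\cD$, all vacua
in $\B$ lie in the interior of $\B'$. The set $Y(q)$ is finite, and
$\sum_{y\in Y(q)}I_y(P)$ is holomorphic in $q\in\cD$ and in any further
parameters on which $P$ and $\phi$ depend holomorphically.
\end{prop}
\begin{proof}
Consider vacua $u_j\to u_*\in\B$ for parameters $q_j$ and twists in the
family. Let $D$ be the smallest subtorus whose Lie algebra contains $u_*$,
and let $L$ be its centralizer. In \eqref{bethe}, write each weight not
vanishing at $u_*$ as
$\alpha_i(u_*)\bigl(1+\alpha_i(u-u_*)/\alpha_i(u_*)\bigr)$. The equations
become those of $(L,V^D)$ in the variable $u-u_*$, with bounded twists.
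The parameter is divided by a bounded factor and by the constant
\[ \lambda\mapsto(-1)^{\lr{2\rho-2\rho_L}\lambda}
\prod_{\alpha_i(u_*)\ne0}\alpha_i(u_*)^{\lr{\alpha_i}\lambda}.\]
This constant is trivial on each coroot of $L$, as one sees by pairing
weights under the corresponding reflection. For large $j$ the stabilizer
of $u_j$ lies in the Weyl group of $L$. Hence $u_j-u_*$ is a vacuum of
$(L,V^D)$.

If the first assertion fails, there is such a sequence with $u_*\ne0$ and
$q_j$ tending to the $\theta$-limit. This contradicts Lemmas \ref{luna}
and \ref{empty}(2). If instead $q_j$ stays in a compact set, then Lemma
\ref{empty}(1) gives $V^D=0$, that is, $u_*\in U$. Thus Lemma \ref{cont}
applies.
\end{proof}

\subsection{Homogeneity}
We may now expand the right side of \eqref{eq:main} in a Laurent series,
absolutely convergent on $\cD$:
\[ \sum_{y\in Y(q)}I_y(P)=\sum_dB_d(P,\phi)\,q^d.\]
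By Proposition \ref{gap}, the coefficients depend only on the germs of $P$
and $\phi$ at $0$. It remains to prove that $A_d=B_d$.

Give weight $m$ to the Taylor coefficients of degree $m$ of $P$, and
weight $m-1$ to those of $\phi$. Clearly $A_d$ is a polynomial in these
coefficients, linear in $P$ and homogeneous of weight $N_d$.

\begin{prop}\label{homog}
The same is true of $B_d$. In particular, $B_d=0$ if $N_d<0$.
\end{prop}
\begin{proof}
Put $P_\epsilon(u)=P(\epsilon u)$ and
$\phi_\epsilon(u)=\phi(\epsilon u)/\epsilon$. For $|\epsilon|\le1$ the
$\phi_\epsilon$ form a bounded holomorphic family. For $0<\epsilon\le1$,
the map $u\mapsto\epsilon u$ takes the vacua for $(q,\phi_\epsilon)$ to
those for $(\epsilon^\kappa q,\phi)$. It multiplies $S$ by $\epsilon$, and
multiplies the local terms by $\epsilon^{(g-1)(n-\dim G)}$. Hence
\[ B_d(P_\epsilon,\phi_\epsilon)=\epsilon^{N_d}B_d(P,\phi).\]
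The left side is holomorphic at $\epsilon=0$, so $B_d=0$ if $N_d<0$.
Otherwise, delete from $P$ and $\phi$ the terms of weight greater than
$N_d$. This changes $P_\epsilon$ and $\phi_\epsilon$, and thus the left
side, by $O(\epsilon^{N_d+1})$. It therefore leaves $B_d(P,\phi)$
unchanged. So $B_d$ is an entire weighted homogeneous function of finitely
many coefficients. It is linear in $P$, and the coefficients of $\phi$
have positive weights, so it is a polynomial.
\end{proof}

\section{An index formula for quasimap spaces}\label{sec:index}

In this section and the next, $\theta$ is an integral character. We
identify $\C[T]^W$ with the complexified representation ring of $G$. For
$f\in\C[T]^W$ we have the classes $f_o=\cE_o(f)$ and
$\Ind f=R\pi_*(\cE(f)\otimes K_C^{1/2})$ on the stack $\Bun_G$ of
$G$-bundles on $C$.

Choose a faithful representation $V_0$, with weights $\mu$, and set
\[ \cL=\det(\Ind V_0)^{-1},\qquad
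b(\eta,\eta')=\sum_\mu\lr\mu\eta\lr\mu{\eta'}.\]
From now on we use the norm defined by $b$, and its dual. Replacing $V_0$
by a multiple, we arrange that
\begin{equation}\label{level}
\sum_i|\alpha_i|^2+\sum_{a\in\Delta}|a|^2\le\tfrac12.
\end{equation}
Let $\|f\|$ be the largest norm of an exponent occurring in $f$.

\begin{prop}\label{quant}
Fix $d$ and $\psi_1,\dots,\psi_l\in\C[T]^W$. There is $c_0>0$ such that,
for all large $k$ and all $f$ with $\|f\|\le c_0k$, the class
$\cF=\cL\otimes(x^{k\theta}f)_o\otimes\prod_m(-\Ind\psi_m)$ satisfies
\[ \chi(Q_d,\cO^\vir\otimes\cF)=\sum_{m\ge0}
\chi\bigl(\Bun_G^d,\cF\otimes\Sym^m(R\pi_*\cE(V))^\vee\bigr).\]
Only finitely many terms on the right are nonzero.
\end{prop}

We recall the results needed for the proof. Let $\cM$ be the quasi-smooth
derived stack of all pairs $(E,s)$ of degree $d$. A \emph{filtration} of
$(E,s)$ consists of a nonzero rational cocharacter $\eta$ and a reduction
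of $E$ to its parabolic subgroup, such that $s$ lies in the subbundle
given by the weights with $\lr{\alpha_i}\eta\ge0$. The associated Levi
bundle has a degree $\delta$, which we view as a rational central
cocharacter of the Levi subgroup. The weight of
$\cL\otimes(x^{k\theta})_o$ at the associated graded pair is
$k\lr\theta\eta-b(\eta,\delta)$. Put
\[ M(E,s)=\sup\frac{b(\eta,\delta)-k\lr\theta\eta}{|\eta|},\]
the supremum being over all filtrations.

By \cite[Theorem 1.2]{HLH}, this invariant defines a
$\Theta$-stratification of $\cM$, with semistable locus $\{M\le0\}$. The
center of an unstable stratum consists of graded pairs whose canonical
filtration realizes $M$. Let $\mathbb T^-$ be the part of the tangent
complex of $\cM$ on the center which has negative weight. We use the
vanishing theorem underlying virtual nonabelian localization
\cite{HL1,HL2}: \emph{the cohomology of a perfect complex $\cF$ with
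supports in a stratum vanishes if all weights of
$\cF\otimes\det\mathbb T^-$ on the center are negative.}

Finally, let $\xi$ be the Harder--Narasimhan type of $E$. Every parabolic
reduction satisfies $b(\eta,\delta)\le|\eta||\xi|$ \cite{Be}. If
$\xi\ne0$, the canonical reduction is a filtration of $(E,s)$ with
$\eta=\delta=\xi$. Indeed, the graded pieces of $E(V)$ are semistable
\cite{RR}, so those of negative slope have no sections.

\begin{proof}[Proof of Proposition \ref{quant}]
By linearity we may assume that $f$ and the $\psi_m$ are representations,
so that $\pm\cF$ is a perfect complex. The constants below are independent
of $k$ and $f$.

\emph{Step 1: quasimaps are semistable for large $k$.}
Every filtration of a quasimap has $\lr\theta\eta\ge c|\eta|$. In
particular $c|\xi|\le\lr\theta\xi=\lr\theta d$. Thus
$M\le|\xi|-ck<0$ for large $k$.

\emph{Step 2: all other pairs have $M\ge c'k$, with $c'>0$.}
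The value of $s$ at the generic point of $C$ is unstable. Let $\eta$ be
its optimal destabilizing cocharacter, normalized by
$\lr\theta\eta=-|\eta|^2$. There are finitely many possibilities for
$\eta$ up to conjugacy. The optimal parabolic is defined over the function
field of $C$ \cite{Ke}, so it extends to a reduction over $C$ and gives a
filtration. The graded section is generically semistable for the Levi
subgroup and the character $\theta+b(\eta,\cdot)$ \cite{RR,Ho}. Evaluating
a semi-invariant on it yields a nonzero section of a line bundle on $C$,
whence $\lr\theta d+b(\eta,\delta)\ge0$. Therefore
$M\ge k|\eta|-\lr\theta d/|\eta|$, which proves the claim for large $k$.

\emph{Step 3: the weights on the centers.}
The canonical reduction of $E$ gives
$|\xi|^2-k\lr\theta d\le M|\xi|$. Hence
\[ |\xi|\le\max(M,0)+\const\sqrt k.\]
In particular, the substacks on which $M$ is bounded above are
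quasi-compact. At a graded pair, the Levi bundle induces a reduction to
the parabolic subgroup of $\delta$, so that $|\delta|\le|\xi|$. By
Riemann--Roch, the weight of $\det\mathbb T^-$ is
\[ \sum_{\lr{\alpha_i}\eta<0}\lr{\alpha_i}\eta(\lr{\alpha_i}\delta+1-g)
-\sum_{\lr a\eta<0}\lr a\eta(\lr a\delta+1-g).\]
By \eqref{level} this is at most $|\eta|(|\delta|/2+\const)$. So on the
center of an unstable stratum, every weight of
$\cF\otimes\det\mathbb T^-$ is at most
\[ |\eta|\bigl(-M/2+\|f\|+\const\sqrt k\bigr).\]
By Step 2, this is negative if $\|f\|\le c'k/4$ and $k$ is large.

Adding the strata one at a time and passing to the limit, we obtain
$R\Gamma(\cM,\cF)=R\Gamma(Q_d,\cF)$, where $Q_d$ carries its derived
structure. Now $\cM$ is the relative spectrum of
$\Sym(R\pi_*\cE(V))^\vee$ over $\Bun_G^d$. The symmetric powers are the
weight spaces for the action of $\C^*$ which scales $s$. Decomposing the
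finite-dimensional cohomology of $Q_d$ under this action gives the result.
\end{proof}

\section{Tropical estimates for the multiplicative equations}
\label{sec:tropical}

Assume (I), and assume that the derived group of $G$ is simply connected.
Then $\pi_1(G)$ is free, $T/W$ is smooth, and the stabilizer of $x\in T$
is generated by the reflections in the roots with $x^a=1$ \cite{St}.

Put $b'=b+\sum_{a>0}a\otimes a$. Fix $\psi_1,\dots,\psi_l\in\C[T]^W$. For
$|t|\le1$ and small $\tau_1,\dots,\tau_l$, consider the equations
\begin{equation}\label{kbethe}
(-1)^{\lr{2\rho}\lambda}\,x^{b'(\lambda)}\,
e^{\sum\tau_m\partial_\lambda\psi_m(x)}
\prod_i(1-tx^{-\alpha_i})^{\lr{\alpha_i}\lambda}=q^\lambda,
\qquad\lambda\in\Gamma,
\end{equation}
on the part of $T$ where no factor $1-tx^{-\alpha_i}$ vanishes. We define
vacua and local terms as in \S\ref{sec:vacua}, with $T/W$ in place of
$\gt/W$ and with
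\[ \nu=\frac{\prod_{a\in\Delta}(1-x^{-a})}{\prod_i(1-tx^{-\alpha_i})}
\,(du)^{\otimes2},\qquad x=e^u.\]
Lemma \ref{cont} holds unchanged.

\subsection{The position of the vacua}
In this subsection $\tau=0$. Let $x$ be a solution, let $v=\log|x|$, and
put $s_i=\lr{\alpha_i}v$. Taking logarithms of absolute values in
\eqref{kbethe} and pairing with $v$, we find
\[ \lr{\log|q|}v=b'(v,v)+\sum_is_i\log|1-tx^{-\alpha_i}|.\]
A summand with $s_i>0$ is at least $s_i\log(1-e^{-s_i})\ge-1$. A summand
with $s_i<0$ is at least $-s_i^2-|s_i|\log2$. Thus \eqref{level} gives
\begin{equation}\label{coercive}
\lr{\log|q|}v\ge\tfrac14|v|^2-\const.
\end{equation}

The next lemma compares \eqref{kbethe} with \eqref{bethe}.

\begin{lemma}\label{model}
Let $x_j=z_je^{u_j}$ be vacua for $q_j$ and $t_j=t_*e^{-w_j}$, where
$u_j\to0$ and $w_j\to0$. Suppose that each root $a$ has either $z_j^a=1$
for all $j$, or $z_j^a$ bounded away from $1$. Suppose that the same
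alternative holds for each $t_*z_j^{-\alpha_i}$. Let $L\supset T$ be the
connected subgroup with the roots of the first kind, and let $V'$ be the
sum of the weight spaces of the first kind.

Then for large $j$ the point $u_j$ is a vacuum of $(L,V')$, with weights
shifted by $w_j$, with bounded twists, and with parameters $q_j'$ such that
\[ \log|q'_j|=\log|q_j|+O\bigl(1+\bigl|\log|z_j|\bigr|\bigr).\]
\end{lemma}
\begin{proof}
Substitute $x=z_je^u$. For a weight of $V'$, the factor
$1-t_jx^{-\alpha_i}$ is $\alpha_i(u)+w_j$ times a unit whose logarithm is
uniformly bounded near $u=0$. For any other weight, it is
$1-t_jz_j^{-\alpha_i}$ times such a unit. The units and
$e^{b'(u,\lambda)}$ are absorbed as in Remark \ref{absorb}. There remains
the constant
\[ \lambda\mapsto(-1)^{\lr{2\rho-2\rho_L}\lambda}z_j^{b'(\lambda)}
\prod_{\alpha_i\text{ not in }V'}
(1-t_jz_j^{-\alpha_i})^{\lr{\alpha_i}\lambda},\]
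whose logarithmic size is as stated. It is trivial on a coroot $a^\vee$ of
$L$: the character $b'(a^\vee)$ is an integer multiple of $a$, and the
weights pair off under the reflection. Finally, the stabilizer of $x_j$ in
$W$ equals that of $u_j$ in the Weyl group of $L$, so the two notions of
vacuum agree.
\end{proof}

\begin{lemma}\label{compact}
For $|t|\le1$ and $q$ in a compact set, the vacua of \eqref{kbethe} are
bounded in $T$, and the factors $1-tx^{-\alpha_i}$ are bounded away from
$0$ on them.
\end{lemma}
\begin{proof}
Boundedness follows from \eqref{coercive}. Suppose that
$(x_j,t_j)\to(x_*,t_*)$, with $t_*x_*^{-\alpha_i}=1$ for some $i$. Apply
Lemma \ref{model} with $z_j=x_*$. Then $V'\neq0$, and $\C[V']^L=\C$ by
Lemma \ref{luna}. This contradicts Lemma \ref{empty}(1).
\end{proof}

Let $\Sigma\subset T$ be the union of $\{1\}$ and those finite subgroups
which are intersections of kernels of weights and roots. It is a finite
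set. It contains every element of $T$ which fixes a stable point, since
the weights occurring in such a point span $\gt^*$.

\begin{lemma}\label{locate}
Let $x_j$ be vacua for $t=1$ and $\log|q_j|=-R_j\theta$, where
$R_j\to\infty$. If $\log|x_j|=o(R_j)$, then a subsequence of $x_j$
converges to a point of $\Sigma$.
\end{lemma}
\begin{proof}
Pass to a subsequence along which, for each weight or root $\mu$, either
$x_j^\mu\to1$ or $x_j^\mu$ stays away from $1$. Let $D$ be the common
kernel of the $\mu$ of the first kind. Then $x_j=z_je^{u_j}$ with
$z_j\in D$ and $u_j\to0$. By Lemma \ref{model}, the $u_j$ are vacua for
the connected centralizer of $D$ acting on $V^D$, with parameters tending
to the $\theta$-limit. By Lemmas \ref{luna} and \ref{empty}(2), the group
$D$ is finite.
\end{proof}

\subsection{The sum over all vacua}
For $f\in\C[T]^W$, sum the local terms of $f$ over those vacua which, for
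small $\tau$, lie near the vacua at $\tau=0$. Let $K(f;q,t)$ be the
derivative $\partial_{\tau_1}\cdots\partial_{\tau_l}$ of this sum at
$\tau=0$. By Lemmas \ref{cont} and \ref{compact}, it is continuous on
$\cK\times\{|t|\le1\}$, and holomorphic in $q$ and in $|t|<1$. Denote the
coefficient of $q^d$ in its Laurent expansion by $K_d(f;t)$.

We use the theorem of Teleman and Woodward \cite[Theorem 2.15]{TW} in the
following form. For formal variables $\tau_m$,
\begin{equation}\label{tw}
\chi\bigl(\Bun_G,\cL\otimes f_o\otimes
e^{-\sum\tau_m\Ind\psi_m}\bigr)
=\sum_xf(x)\left(\frac{\det(b'+\sum\tau_m\partial^2\psi_m)(x)}
{\prod_{a\in\Delta}(1-x^{-a})}\right)^{g-1},
\end{equation}
where $x$ runs over the $W$-orbits of regular formal solutions of
\eqref{kbethe} with $t=0$ and $q=1$. The sign of $\tau$ is normalized so
that, for $G=\C^*$, this is Riemann--Roch on the Jacobian.

\begin{prop}\label{sum}
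In the situation of Proposition \ref{quant},
\[ \chi(Q_d,\cO^\vir\otimes\cF)=K_d(x^{k\theta}f;1).\]
\end{prop}
\begin{proof}
As in \cite{TW,HLH}, we express symmetric powers by Adams operations.
Serre duality gives the class of $(R\pi_*\cE(V))^\vee$ as
$-\Ind V^*-(g-1)V_o^*$. The $m$th Adams operation takes $\Ind\psi$ to
$\frac1m\Ind(\psi(x^m))$. Hence, for the purpose of computing indices,
\[ \sum_mt^m\Sym^m(R\pi_*\cE(V))^\vee=
\Bigl(\prod_i(1-tx^{-\alpha_i})^{g-1}\Bigr)_o\otimes
\exp\Bigl(-\Ind\sum_i\operatorname{Li}_2(tx^{-\alpha_i})\Bigr).\]
Inserting this in \eqref{tw} produces the sum of the local terms of the
regular formal solutions of \eqref{kbethe}, for $q=1$.

To introduce $q$, translate all the functions inserted by an element $z$
of the connected center of $G$. On $\Bun_G^d$, only the part whose central
weight cancels that of $\cL$ has nonzero index. Thus the contribution of
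degree $d$ is multiplied by $z^{b(d)}$. On the right side, the substitution
$x\mapsto zx$ gives \eqref{kbethe} with $q^\lambda=z^{b(\lambda)}$. Every
$q\in\cK$ has this form.

At $t=\tau=0$, the germ $S$ at a solution is $b'(u,u)/2$ in exponential
coordinates. A definite invariant quadratic form has nonzero differential
at the origin of the quotient by a nontrivial reflection group. So the
vacua at $t=\tau=0$ are exactly the regular solutions, and they are
nondegenerate. It follows that the Taylor series of $K_d(x^{k\theta}f;t)$
at $t=0$ is
\[ \sum_mt^m\chi\bigl(\Bun_G^d,\cF\otimes
\Sym^m(R\pi_*\cE(V))^\vee\bigr).\]
By Proposition \ref{quant} this is a polynomial, and by continuity we may
set $t=1$.
\end{proof}

\section{The proof of the main result}\label{sec:proof}

\subsection{Simply connected derived group}
We keep the assumptions of \S\ref{sec:tropical} and prove that $A_d=B_d$.
For a given twist, neither side changes when $\theta$ is replaced by a
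nearby rational parameter, or by a positive multiple. So we may take
$\theta$ integral.

By Proposition \ref{homog}, it suffices to consider homogeneous invariant
polynomials $P,\phi_1,\dots,\phi_l$ with $\deg\phi_m\ge2$ and
$\deg P+\sum(\deg\phi_m-1)=N_d$, and to show that
\begin{equation}\label{goal}
\int_{[Q_d]^\vir}P(\cE_o)\prod_m\bigl(-\pi_*\phi_m(\cE)\bigr)
=\partial_{\tau_1}\cdots\partial_{\tau_l}\big|_{\tau=0}
B_d\Bigl(P,\sum\tau_m\phi_m\Bigr).
\end{equation}
Denote the two sides by $\mathsf A$ and $\mathsf B$. By homogeneity,
$\mathsf B$ is unchanged if we add terms of higher order to $P$ and the
$\phi_m$, or add a fixed twist to $\sum\tau_m\phi_m$. Choose
$f,\psi_m\in\C[T]^W$ such that $f(e^u)$ and $\psi_m(e^u)$ have leading
terms $P$ and $\phi_m$.

\emph{Step 1: a peak function.}
Choose $f_0\in\C[T]^W$ with $f_0(1)=1$ and $f_0=0$ on
$\Sigma\setminus\{1\}$. Consider the vacua of \eqref{kbethe} for $t=1$,
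$\tau=0$, and $q$ on the compact torus
$\cK_R=\{\log|q|=-R\theta\}$. Fix a bounded neighborhood $\mathcal N$ of
$\Sigma$. By Lemma \ref{locate} there is $c_1>0$ such that, for large $R$,
every vacuum outside $\mathcal N$ has $|v|\ge c_1R$, where $v=\log|x|$. At
such a vacuum, \eqref{coercive} gives $\lr\theta v\le-c_1|v|/5$ once $R$ is
large. Choose an integer $k_1$ with
\[ k_1\min(c_0,c_1/5)>\|f_0\|,\qquad\text{and put}\quad
F=x^{k_1\theta}f_0.\]
Since $|f_0(x)|\le\const\cdot e^{\|f_0\||v|}$, the function $F$ tends to
$0$ on the vacua outside $\mathcal N$ as $R\to\infty$. The vacua inside
$\mathcal N$ approach $\Sigma$, by Lemma \ref{locate}. Thus, for a small
ball $\B$ and for $R$ large,
\begin{equation}\label{peak}
\text{every vacuum lies in the interior of }\exp\B
\text{ or satisfies }|F|<1/2.
\end{equation}

\emph{Step 2: the $B$-side.}
On $\exp\B$, the equations \eqref{kbethe} with $t=1$ are the equations
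\eqref{bethe} for the twist $\phi_0+\sum\tau_m\psi_m(e^u)$, where
\[ \phi_0=\tfrac12b'(u,u)+
\sum_i\int_0^{\alpha_i(u)}\log\frac{1-e^{-w}}w\,dw.\]
The two forms $\nu$ differ by an invariant unit equal to $1$ at the origin.
Fix $R$ so large that \eqref{peak} holds and $\cK_R$ lies in the domain of
Proposition \ref{gap} for these twists. As $F(1)=1$, the vacua in $\exp\B$
contribute exactly $\mathsf B$ to $K_d(fF^j;1)$, for every $j$.

Cover $\cK_R$ by finitely many open sets on which the integral
representation of Lemma \ref{cont} holds. By \eqref{peak}, the cycles
around the other vacua can be chosen inside $\{|F|<1/2\}$. Therefore
\begin{equation}\label{bside}
K_d(fF^j;1)=\mathsf B+O(2^{-j})\qquad(j\to\infty).
\end{equation}

\emph{Step 3: the $A$-side.}
For large $j$, Proposition \ref{sum} applies with $k=k_1j$ and with
$ff_0^j$ in place of $f$. It gives
\[ K_d(fF^j;1)=\chi\Bigl(Q_d,\cO^\vir\otimes\cL\otimes(fF^j)_o\otimes
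\prod_m(-\Ind\psi_m)\Bigr).\]
The virtual Kawasaki--Riemann--Roch theorem \cite{Toe,Ton} expresses this
index as an integral over the inertia stack of $Q_d$. The integrand is the
Chern character, with each eigenbundle weighted by its eigenvalue, times a
class independent of $j$. On the untwisted component it is the usual
virtual Riemann--Roch integrand.

A nontrivial automorphism of a quasimap has finite order, so its conjugacy
class in $G$ is constant along $C$. It fixes a stable point over the
generic point of $C$, so this class meets $\Sigma\setminus\{1\}$. Hence,
on each twisted component, the Chern character of $F_o$ has constant term
zero and is nilpotent. These components contribute nothing for large $j$.
On the untwisted component we have
$\operatorname{ch}\Ind\psi_m=\pi_*\psi_m(e^u)(\cE)$. The integrand is thus
the class in \eqref{goal}, of degree $N_d$, plus terms of higher degree.
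So $K_d(fF^j;1)=\mathsf A$ for large $j$.

Comparing with \eqref{bside}, we obtain $\mathsf A=\mathsf B$. This
completes the induction, and proves the theorem whenever the derived group
is simply connected. In particular, (I) holds for every admissible triple.

\subsection{The general case}
The results of \S\ref{sec:origin} are now available for all $G$, and it
remains to show that $A_d=B_d$. Choose a central extension $\tilde G$ of
$G$ by a torus $(\C^*)^l$, with simply connected derived group. Choose $l$
characters of $\tilde G$ whose restrictions to this torus are independent.
They define an isogeny
\[ \tilde G\to G'=G\times(\C^*)^l,\]
of degree $N$, say. Both groups act on $V\oplus\C^l$, and the parameter
$(\theta,1,\dots,1)$ is admissible.

Let $d'\in\pi_1(\tilde G)\subset\pi_1(G')$. The map of quasimap spaces is
a torsor under the stack of bundles for the kernel, so it is \'etale of
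degree $N^{2g-1}$. Thus $A_{d'}^{\tilde G}=N^{2g-1}A^{G'}_{d'}$. On the
$B$-side, the vacua for a parameter $\tilde q$ are the union of the vacua
for its $N$ extensions to $\pi_1(G')$. The normalization of $du$ multiplies
each local term by $N^{2g-2}$. Thus also
$B_{d'}^{\tilde G}=N^{2g-1}B^{G'}_{d'}$, and $A^{G'}_{d'}=B^{G'}_{d'}$.

Each $d\in\pi_1(G)$ lifts to some
$d'=(d,m_1,\dots,m_l)\in\pi_1(\tilde G)$ with all $m_i\ge0$. The quasimap
space for $G'$ is then $Q_d\times\prod\Sym^{m_i}C$. Let $w_i$ be the new
coordinates on the Cartan subalgebra, and insert $P\prod w_i^{m_i}$. Since
$\int_{\Sym^mC}w^m=1$, the $A$-side is $A_d(P,\phi)$. The new equations
are $w_i=q_i'$, and each contributes the factor $1$ to $eh$. Hence the
$B$-side is $B_d(P,\phi)$. This proves Theorem \ref{main}.\qed

\subsection{Special cases}

\begin{example}[The toric residue mirror theorem]
Let $G=T$, $g=0$ and $\phi=0$, and replace $P$ by $P/(1-\kappa)$ on a
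small ball. The left side of \eqref{eq:main} is the Batyrev--Materov
series. Suppose that $\kappa$ lies in the closure of the chamber $\gc$ of
$\theta$. We claim that all solutions of \eqref{bethe} lie in $\B$ for
$-\log|q|\in R\theta+\gc$ and $R$ large. Otherwise write a solution as
$u=su'$, with $s\ge1$ and $u'\in\partial\B$. Then
\[ -\log|q|+\kappa\log s=-\sum_i\log|\alpha_i(u')|\,\alpha_i.\]
The weights which are sufficiently small at $u'$ do not span $\gt^*$. So
the right side is within bounded distance of the complement of $\gc$. The
left side lies in $R\theta+\bar\gc$, which is a contradiction. The right
side of \eqref{eq:main} is therefore the full localized toric residue, and
we recover \cite[Theorem 4.1]{SV}.
\end{example}

\begin{example}[Characteristic classes]
Let $V_1$ be a representation with weights $\mu$, and let $a$ be a
holomorphic germ with $a(0)=1$. By Grothendieck--Riemann--Roch, inserting
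the multiplicative class of $R\pi_*\cE(V_1)$ defined by $a$ amounts to
multiplying $P$ by $\prod a(\mu)^{1-g}$ and adding
$-\sum\int_0^\mu\log a$ to $\phi$. For $a(w)=1+w$ this is the total Chern
class. When $R^1\pi_*\cE(V_1)=0$, it contains the Euler class used to count
curves in the zero locus of a section of the associated bundle on $X$.
\end{example}

\begin{example}[An irrational series]\label{hirz}
The Hirzebruch surface $\mathbb F_3$ has weights $u_1,u_1,u_2$ and
$w=u_2-3u_1$. For $\phi=0$ the equations reduce to
$(q_2-w^2)^2=9q_1w^5$. Four solutions tend to $0$, while the fifth
satisfies $w_5\sim1/(9q_1)$. For $g=1$ and $P=w$, the series is
\[ \frac1{9q_1}-w_5=18q_1q_2+\cdots,\]
which has degree five over $\C(q_1,q_2)$.
\end{example}

\begin{example}[A vacuum on a wall]\label{kron}
Let $G=(GL_2\times GL_3)/\C^*$, $V=\Hom(\C^2,\C^3)^{\oplus3}$ and
$\theta=\kappa$. Then $X$ is a smooth Fano sixfold with Euler
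characteristic $13$ \cite{Dr}. Take $g=1$, $P=1$ and $\phi=0$. Only $d=0$
contributes, and $Q_0=X$ with obstruction bundle $T_X$. So there are $13$
vacua in $\B$, counted with multiplicity.

As $\kappa$ is divisible by $3$, scaling by cube roots of unity permutes
the vacua. If $a$ is a root of $GL_2$, the $W$-invariant function $a^2$ is
scaled nontrivially, so this action is free where $a\neq0$. Since $3$ does
not divide $13$, there is a vacuum on the wall $a=0$ for every $q\in\cD$.
The sum over regular solutions alone is therefore incorrect.
\end{example}

\end{document}
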